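\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\rK}{\widetilde K_0}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Wh}{Wh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Proof{\noindent{\bf Proof}\quad}
\def\qed{\hfill$\square$\smallskip}

\begin{document}

\title[Nil-terms and Nielsen realization]{Nil-terms and the Nielsen realization problem for groups of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

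\begin{abstract}
We construct closed aspherical manifolds with centerless fundamental group for which a cyclic group of outer automorphisms of odd order is not induced by any topological action. The obstruction is a Nil-term in the degree zero part of Waldhausen's A-theory. We also construct a group which is virtually of type F, but does not act properly and cocompactly on any contractible CW-complex.
\end{abstract}

\maketitle

\section{Introduction}

The Isomorphism Conjecture in A-theory has been proved for virtually poly-$\BZ$ groups \cite{UW}, for hyperbolic and CAT(0) groups \cite{ELPUW}, and for solvable groups \cite{FW,KUWW}. Its main purpose is to describe the automorphisms of a closed aspherical manifold in terms of the fundamental group. For a group $G$, it asserts in particular that the assembly map
\[
H_n^G(E_{\mathcal{VC}yc}G;\BA^{-\infty}_{EG})\to \pi_n\BA^{-\infty}(BG)
\]
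is bijective. Virtually cyclic subgroups are needed here, and not only finite ones, because of the Nil-terms. In degree zero the target is $K_0(\BZ G)$, which is where Wall's finiteness obstruction lives, and the simplest Nil-terms are Bass's groups $NK_0$. We show that these terms obstruct finite group actions on aspherical manifolds.

Let $M$ be a closed aspherical manifold whose fundamental group $\pi$ has trivial center. The \emph{Nielsen realization problem} asks whether every finite subgroup $C$ of $\Out(\pi)$ is induced by an action of $C$ on $M$ by homeomorphisms. Such a subgroup determines an extension $1\to\pi\to\Gamma\to C\to 1$, and a realization gives a proper cocompact action of $\Gamma$ on the universal cover of $M$. The answer is yes for surfaces \cite{Ke}. The counterexamples of Raymond--Scott \cite{RS} have nontrivial center, and for them the extension does not exist. Block--Weinberger \cite{BW} found centerless counterexamples with $C$ of order two, using Cappell's UNil groups, which are $2$-primary. For groups of odd order there are positive results under additional hypotheses (see \cite{DL,Kr}), and to our knowledge no counterexample was known. Our main theorem provides one.

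\begin{thm}\label{main}
Let $p$ be an odd prime and $d\geq 9$. There is a closed aspherical $d$-manifold $M$ with centerless fundamental group $\pi$, and a cyclic subgroup $C$ of order $p^2$ in $\Out(\pi)$, which is not induced by a topological action on any closed manifold homotopy equivalent to $M$. In fact, the extension $\Gamma$ does not act properly and cocompactly on any contractible topological manifold without boundary.
\end{thm}

No tameness is assumed of the action. A group is of \emph{type F} if it has a finite classifying space. It is an old question whether a group which is virtually of type F acts properly and cocompactly on some contractible CW-complex (compare \cite{Bro,LN}). The groups of Leary--Nucinkis \cite{LN} have no cocompact classifying space for proper actions, but they do admit such an action. Our construction also answers this question.

\begin{thm}\label{second}
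For every even $d\geq 10$ there is a group $\Gamma$ which contains the fundamental group of a closed aspherical $d$-manifold with index $23$, and which has no proper cocompact cellular action on a contractible CW-complex.
\end{thm}

\begin{rem}
We prove no new case of the Isomorphism Conjecture, and our proofs do not use it. We also do not settle the topological realization problem for groups of odd prime order. The Nil-terms that we use vanish for such groups, and Theorem \ref{second} excludes only cellular actions.
\end{rem}

\begin{rem}
Connolly--Ko\'zniewski \cite{CK} used Nil-groups to disprove the uniqueness of actions on aspherical manifolds. Swan \cite{Sw} used ideal classes of cyclotomic fields to obstruct actions on finite complexes. That the finiteness obstruction of a compact equivariant ENR is a controlled class goes back to Quinn \cite{Q}; see \cite{RY} for the algebra of controlled classes. The new point in this paper is that such obstructions can be realized by groups, and indeed by finite extensions of aspherical manifold groups (Theorem \ref{realize}).
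\end{rem}

The construction starts from an idempotent matrix $e$ over the group ring of $V=C\times\BZ^q$. We build an HNN extension of right-angled Artin groups with a homomorphism to $\BZ$ whose Novikov complex is given by matrices such as $1-se$. This combines the groups of Bestvina--Brady \cite{BB} with Mather's mapping torus trick, and the kernel has the finiteness ob\-struc\-tion prescribed by $e$. Farrell's fibering theorem \cite{Fa} and Davis's reflection trick \cite{Da} then turn the kernel into a virtual manifold group.

In Section \ref{sec-obstruction} we define the obstruction, and show that a cocompact action on a manifold forces it to satisfy an identity which certain Nil classes violate. Section \ref{sec-groups} contains the construction. Section \ref{sec-proof} combines the two.

Throughout, $p$ is an odd prime and $C$ is a nontrivial finite cyclic $p$-group. We write $\rK$ for $K_0$ modulo the classes of free modules. If $y\in\rK(\BZ V)$ is the class of $P$, then $\bar y$ is the class of the dual $P^*$, made into a left module by $g\mapsto g^{-1}$.

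\section{The finiteness obstruction of a group with torsion}\label{sec-obstruction}

\subsection{The obstruction}
Let $\Gamma$ be a group. Let $\CS$ be the $\Gamma$-set of its subgroups of order $p$, and let $\mathcal C(\Gamma)$ be the mapping cone of the augmentation $\BZ[\CS]\to\BZ$. A chain complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules. It then has an Euler characteristic in $\rK$, which is additive in exact triangles.

\begin{defn}\label{def-w}
Let $r\colon\Gamma\to V$ be a homomorphism. If $\BZ V\otimes^{L}_{\BZ\Gamma}\mathcal C(\Gamma)$ is perfect, we denote its Euler characteristic by $w(\Gamma,r)\in\rK(\BZ V)$.
\end{defn}

This class is natural in $V$. For a $\Gamma$-space $X$, let $X^{\mathrm s}$ be the set of points with nontrivial stabilizer. Call $X$ a \emph{model} if $X$ is contractible and $X^{\mathrm s}$ is the topological disjoint union of the fixed sets $X^H$, $H\in\CS$, each of which is contractible. The singular chain complex $S_*(X,X^{\mathrm s})$ of a model consists of free $\BZ\Gamma$-modules and is quasi-isomorphic to $\mathcal C(\Gamma)$. Hence $w(\Gamma,r)$ can be computed from $\BZ V\otimes_{\BZ\Gamma}S_*(X,X^{\mathrm s})$, for any model $X$.

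\subsection{Primitive classes}
Put $V_0=C\times\langle t\rangle$, where $t$ has infinite order, and let $A$ be the free abelian group on $a,b$. For $x\in\rK(\BZ V_0)$ and $g\in A$, let $x(g)\in\rK(\BZ[C\times A])$ be the image of $x$ under the homomorphism which fixes $C$ and sends $t$ to $g$.

\begin{defn}
The class $x$ is \emph{primitive} if $x(ab)-x(a)-x(b)+x(1)=0$.
\end{defn}

Let $V_0$ act on $\BR$, with $C$ acting trivially and $t$ by the unit translation. A \emph{module over $\BR$} is the free abelian group on a free $V_0$-set, together with an equivariant map from this set to $\BR$, called the position. A homomorphism of such modules has \emph{radius} less than $\delta$ if its nonzero coefficients only connect basis elements whose positions differ by less than $\delta$.

\begin{lem}\label{small}
Let $e$ be an idempotent $\BZ V_0$-endomorphism of radius less than $1/5$ of a finitely generated module over $\BR$. Then the class $x$ of its image is primitive.
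\end{lem}

\Proof Choose a $\BZ V_0$-basis with positions $\theta_i\in[0,1)$. A nonzero entry of $e$ has the form $c_{ij}t^{n_{ij}}$ with $c_{ij}\in\BZ C$ and $|\theta_j+n_{ij}-\theta_i|<1/5$. Put $\epsilon_i=\lfloor\theta_i+\frac12\rfloor$ and $m_{ij}=n_{ij}+\epsilon_j-\epsilon_i$, and consider the matrix
\[
e(a,b)=\big(c_{ij}\,a^{n_{ij}}\,b^{m_{ij}}\big).
\]
A diagonal matrix conjugates it to the matrix obtained from $e$ by setting $t=ab$. So it is an idempotent of class $x(ab)$. The numbers $n_{ij}$ and $m_{ij}$ count, with signs, the points of $\BZ$ and of $\frac12+\BZ$ that are crossed on the way from $\theta_i$ to $\theta_j+n_{ij}$. Thus $a$ occurs only in entries for which $\theta_i$ and $\theta_j$ are within $1/5$ of $\BZ$, and $b$ occurs only in entries for which they are within $1/5$ of $\frac12$.

For idempotents $f,f'$ of the same size, put $Z=\left(\begin{smallmatrix}f'&1-f'\\1-f'&f'\end{smallmatrix}\right)$. Then $Z^2=1$, and
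\[
\Delta(f,f')=Z\begin{pmatrix}f&0\\0&1-f'\end{pmatrix}Z=\begin{pmatrix}1&0\\0&0\end{pmatrix}+Z\begin{pmatrix}f-f'&0\\0&0\end{pmatrix}Z
\]
is an idempotent of class $[f]-[f']$ in $\rK$. Take $f=e(a,b)$ and $f'=e(1,b)$. The matrix $f-f'$ is supported on indices whose positions are within $1/5$ of $\BZ$. The rows and columns of $f$ and $f'$ with such an index do not involve $b$. Hence $\Delta(f,f')$ does not involve $b$, so it equals $\Delta(e(a,1),e(1,1))$. This gives $x(ab)-x(b)=x(a)-x(1)$. \qed

\begin{lem}\label{nil}
Suppose that $C$ has order $p^2$, and let $\eta=\pm1$. There is $y\in\rK(\BZ V_0)$ such that $\bar y=\eta y$ and $ky$ is not primitive for any integer $k$ prime to $p$.
\end{lem}

\Proof We use the classical computation of Picard groups by patching (see \cite{BM}). Let $C'$ be the quotient of $C$ of order $p$, let $\zeta$ be a primitive root of unity of order $p^2$, and put $R=\BF_p[C']$. The ring $\BZ C$ is the pullback of the surjections $\BZ[\zeta]\to R\leftarrow\BZ C'$. For a free abelian group $B$, the Mayer--Vietoris sequence \cite[\S3]{Mi} gives an exact sequence
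\[
K_1(\BZ[\zeta][B])\oplus K_1(\BZ C'[B])\to K_1(R[B])\xrightarrow{\ \partial\ }K_0(\BZ[C\times B]),
\]
natural in $B$. For a unit $u$, we have $\partial[u]=[P_u]-1$, where $P_u$ is the rank one projective module patched by $u$. The dual of $P_u$ is $P_{\bar u^{-1}}$.

Let $\nu\in R$ be the sum of the elements of $C'$. Then $\nu^2=0$ and $\bar\nu=\nu$. So
\[
y_f=\partial[1+\nu f]\in\rK(\BZ[C\times B]),\qquad f\in\BF_p[B],
\]
is additive in $f$, and $\overline{y_f}=-y_{\bar f}$.

We claim that $y_f=0$ only if $f$ is constant. Since $\partial[1+\nu f]$ has rank zero, it then vanishes in $K_0$. Taking determinants, we see that $1+\nu f$ is a product of images of units of $\BZ[\zeta][B]$ and $\BZ C'[B]$. A unit of either ring is a constant times an element of $B$. This is clear for the domain $\BZ[\zeta]$. For $\BZ C'$ it follows by embedding in $\BZ\times\BZ[\zeta^p]$, as the two components agree in $\BF_p[B]$. Hence $1+\nu f\in R^\times\cdot B$, and $f$ is constant.

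Now take $f=t-\eta t^{-1}$ and $y=y_f$. Then $\bar f=-\eta f$, so $\bar y=\eta y$. The element $k\big(f(ab)-f(a)-f(b)+f(1)\big)$ of $\BF_p[A]$ is not constant, so $ky$ is not primitive. \qed

The class $y=y_t-\eta y_{t^{-1}}$ lies in the two summands $NK_0(\BZ C)$ of the Bass--Heller--Swan decomposition of $K_0(\BZ V_0)$.

\subsection{Actions on manifolds}
We use the following facts about topological actions.
\begin{enumerate}[label=(T\arabic*)]
\item If a finite $p$-group acts on a contractible topological manifold without boundary, then the fixed set is an $\BF_p$-acyclic orientable $\BF_p$-cohomology manifold \cite[Chapters III and V]{Bo}.
\item A second countable $\BF_p$-cohomology manifold of dimension at most two is a topological manifold \cite[V.16]{Bre}.
\item A finite-dimensional compact metric $C$-space, all of whose fixed sets are ENRs, is an equivariant neighborhood retract in a representation of $C$ \cite{Ja}.
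\end{enumerate}

\begin{prop}\label{primitive}
Let $r\colon\Gamma\to V_0$ be an epimorphism such that the kernel $\pi$ of $\Gamma\to V_0\to C$ is torsion-free. Suppose that the normalizer of every subgroup of order $p$ is isomorphic to $C\times\BZ^q$, where $q=1$ or $q=2$. If $\Gamma$ acts properly and cocompactly on a contractible topological manifold $X$ without boundary, then $w(\Gamma,r)$ is defined and primitive.
\end{prop}

\Proof We first determine the fixed sets. Let $H\in\CS$, and let $H'\cong C$ be the torsion subgroup of its normalizer. The subgroups $H$ and $H'$ have the same normalizer, and it acts cocompactly on $X^H$ and on $X^{H'}$. Thus $\BZ^q$ acts freely and cocompactly on both of these acyclic cohomology manifolds. A subgroup of finite index preserves their orientations, and its quotients have the $\BF_p$-cohomology of a $q$-torus. So both have dimension $q$. By (T2) they are acyclic manifolds, hence homeomorphic to $\BR^q$. As $X^{H'}$ is closed in $X^H$, invariance of domain gives $X^{H'}=X^H$.

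Every stabilizer embeds in $C$, so it has at most one subgroup of order $p$. The sets $X^H$ are therefore disjoint, and they form a locally finite family. Hence $X$ is a model. Moreover $C$ acts on the closed manifold $M=X/\pi$, freely away from a fixed set which is itself a closed manifold. By (T3), $M$ is contained in a finite simplicial $C$-complex $K$ which admits an equivariant retraction $\rho\colon K\to M$. Put $n=\dim K$.

Let $\bar M=X/\ker r$, an infinite cyclic cover of $M$, and let $\bar K$ be its pullback along $\rho$. These are $V_0$-spaces, and $\rho$ lifts to a retraction $(\bar K,\bar K^{\mathrm s})\to(\bar M,\bar M^{\mathrm s})$ of the inclusion $\iota$. Using a partition of unity, choose a $V_0$-map $\phi\colon\bar M\to\BR$, and extend it to $\bar K$ by $\phi\circ\rho$.

Fix $\delta>0$. Subdivide $K$ equivariantly, so that fixed sets are subcomplexes and $\phi$ varies by less than $\delta$ on each closed star of $\bar K$. Let $D$ be the simplicial chain complex of $(\bar K,\bar K^{\mathrm s})$. Let $S(\bar K)$ and $S(\bar M)$ be the relative singular chain complexes of the two pairs, generated by those simplices on which $\phi$ varies by less than $\delta$. All three consist of modules over $\BR$, the position of a simplex being the value of $\phi$ at its barycenter. The complex $D$ is finitely generated, and $S(\bar M)$ is chain homotopy equivalent to $\BZ V_0\otimes_{\BZ\Gamma}S_*(X,X^{\mathrm s})$.

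Let $j\colon D\to S(\bar K)$ be the usual inclusion. The standard comparison of simplicial and singular homology gives a chain map $\alpha\colon S(\bar K)\to D$ and a chain homotopy $h'\colon j\alpha\simeq 1$. One subdivides each singular simplex until its pieces lie in open stars, and then uses closed stars and their fixed sets as acyclic carriers. This is equivariant and respects $\bar K^{\mathrm s}$, and $j,\alpha,h'$ have radius less than $3\delta$. The maps $\iota$ and $\rho$ have radius zero. Therefore
\[
f=\alpha\iota\colon S(\bar M)\to D,\qquad g=\rho j\colon D\to S(\bar M),\qquad h=\rho h'\iota\colon gf\simeq 1
\]
have radius less than $3\delta$.

Thus $S(\bar M)$ is finitely dominated. By Ranicki's instant finiteness obstruction \cite[\S3]{Ra1}, its class in $\rK(\BZ V_0)$ is represented by an idempotent on $D_0\oplus\dots\oplus D_n$ whose blocks are integral combinations of the identity, the differential, and the maps $fh^ig$ with $0\leq i\leq n$. This idempotent has radius less than $3(n+2)\delta$. Since $n$ does not depend on $\delta$, Lemma \ref{small} applies when $\delta$ is small. \qed

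\section{Groups with prescribed obstruction}\label{sec-groups}

This section is devoted to the following realization theorem.

\begin{thm}\label{realize}
Let $V=C\times\BZ^q$ with $0\leq q\leq 2$, and let $d\geq 9$ satisfy $d\equiv q \bmod 2$. Let $y\in\rK(\BZ V)$ satisfy $\bar y=(-1)^dy$. Then there are a group $\Gamma$ and an epimorphism $r\colon\Gamma\to V$ with the following properties, where $\pi$ is the kernel of $\Gamma\to V\to C$.
\begin{enumerate}[label=(\roman*)]
\item $\pi$ is the fundamental group of a closed aspherical PL manifold of dimension $d$, and the centralizer of $\pi$ in $\Gamma$ is trivial.
\item The normalizer of every subgroup of order $p$ is mapped isomorphically onto $V$ by $r$.
\item $w(\Gamma,r)$ is defined and equals $\pm 2^{d+1}y$.
\end{enumerate}
\end{thm}

\subsection{An HNN extension of right-angled Artin groups}
Choose an idempotent $m\times m$ matrix $e$ over $\BZ V$ whose image $P$ represents $y$. Let $B_0$ be a finite connected simplicial $2$-complex with fundamental group $V$, and let $B$ be its wedge with $2m$ copies of $S^2$. The cellular chain complex of the universal cover is
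\[
C_*(\widetilde B)=C_*(\widetilde B_0)\oplus(\BZ V)^m\oplus(\BZ V)^m,
\]
with the last two summands in degree two. Let $a_0,a_1\colon B\to B$ be maps which are the identity on $B_0$ and induce $1\oplus1\oplus e$ and $1\oplus e\oplus1$ respectively.

Replace $a_0$ and $a_1$ by simplicial approximations on a common subdivision, form the simplicial mapping cylinder of $a_0\sqcup a_1\colon B\sqcup B\to B$, and subdivide it barycentrically. Let $L'$ be the universal cover of the cylinder, and let $L$ be the universal cover of the subdivided source $B$. These are simply connected flag complexes of dimension at most three, on which $V$ acts freely and cocompactly. The two ends of the cylinder give equivariant embeddings $i_0,i_1\colon L\to L'$ onto full subcomplexes. After collapsing $L'$ to $\widetilde B$, they induce the two chain maps above, up to chain homotopy.

Let $A_L$ and $A_{L'}$ be the right-angled Artin groups generated by the vertices of $L$ and $L'$. As the images are full, $i_0$ and $i_1$ induce injections $A_L\to A_{L'}$. Define
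\[
E=\langle A_{L'},\,s\mid s^{-1}i_0(v)s=i_1(v)\text{ for all vertices $v$ of $L$}\rangle,\qquad G=E\rtimes V,
\]
where $V$ permutes the vertices and commutes with $s$. Put $V_1=V\times\langle s\rangle$. Sending every vertex to $s$ defines a retraction $G\to V_1$. Let $\chi\colon G\to\langle s\rangle=\BZ$ be its second component, let $N=\ker\chi$, and let $r\colon N\to V$ be its restriction. We write $\widehat G$ and $\widehat N$ for the kernels of the maps from $G$ and $N$ to $C$. Thus $\widehat G=E\rtimes\BZ^q$.

\begin{lem}\label{fp}
The group $N$ is finitely presented.
\end{lem}

\Proof The group $G$ is an HNN extension of $A_{L'}\rtimes V$ over $A_L\rtimes V$, and $\chi$ is surjective on the edge group. So $N$ acts on the Bass--Serre tree with one orbit of edges, and is an HNN extension of $H_{L'}\rtimes V$ over $H_L\rtimes V$. Here $H_L$ and $H_{L'}$ are the kernels of $\chi$ on the Artin groups.

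The character $\chi$ defines a Morse function on the universal cover of the Salvetti complex of $L$. Its ascending and descending links are isomorphic to $L$, so the level set at height $\frac12$ is simply connected \cite{BB}. This level set contains no vertex, and $V$ acts freely on the simplices of $L$ with finitely many orbits. Hence $H_L\rtimes V$ acts on it freely with finitely many orbits of cells, and is finitely presented. The same holds for $L'$. \qed

Let $Y$ be the graph of spaces for $E$ formed from the two Salvetti complexes. It is aspherical of dimension at most four, and it contains a circle representing $s$. The group $G$ acts on $\widetilde Y$. The preimage of the circle is $G\times_{V_1}\BR$, and the remaining cells are permuted freely, with finitely many orbits. Passing to Borel constructions, we see that $BG$ is obtained from $BV_1$ by attaching finitely many cells of dimension at most four. Let $D$ be the based chain complex of the pair $(BG,BV_1)$ over $\BZ G$.

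Explicitly, let $D(L')$ have a generator $[\sigma]$ in degree $k+1$ for each oriented $k$-simplex $\sigma$ of $L'$, with $g[\sigma]=[g\sigma]$ for $g\in V$. The differential is
\begin{equation}\label{salvetti}
\partial[v_0,\dots,v_k]=\sum_j(-1)^j(v_j-1)[v_0,\dots,\widehat{v_j},\dots,v_k],\qquad[\emptyset]=0.
\end{equation}
Define $D(L)$ in the same way, regarding the vertices of $L$ as elements of $G$ through $i_0$. Then $D$ is the mapping cone of
\[
D(L)\to D(L'),\qquad[\sigma]\mapsto[i_0\sigma]-s[i_1\sigma].
\]

Let $D'$ be the based complex over $\BZ V_1$ given by the same formulas, with each factor $v_j-1$ in \eqref{salvetti} replaced by $1$. Up to a shift, it is the cone of the map $i_0-si_1$ from $C_*(L)[s^{\pm1}]$ to $C_*(L')[s^{\pm1}]$. So, up to a shift, $D'$ is simple homotopy equivalent to the cone of the endomorphism
\begin{equation}\label{matrix}
(1-s)\oplus(1-se)\oplus(e-s)
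\end{equation}
of $C_*(\widetilde B)[s^{\pm1}]$.

\begin{lem}\label{class}
The complex $\BZ V\otimes_{\BZ N}D$ is perfect, with Euler characteristic $\pm2y$.
\end{lem}

\Proof This complex is $\BZ V_1\otimes_{\BZ G}D$, regarded as a complex over $\BZ V$. It is given by the formulas for $D$ with each $v_j-1$ replaced by $s-1$. Multiplication by $(s-1)^{3-k}$ on the generators coming from $k$-simplices embeds $D'$ in it as a subcomplex. The quotient is a bounded complex of finitely generated free $\BZ V$-modules. It therefore suffices to treat $D'$.

The map \eqref{matrix} is injective. The cokernel of $1-s$ is $C_*(\widetilde B_0)$, which is finitely generated and free. Each of $1-se$ and $e-s$ equals $1-s$ on the image of $e$ and is invertible on the kernel of $e$. So each has cokernel $P$, in degree two. \qed

\subsection{Novikov torsion}
Let $\Lambda_\pm$ be the two Novikov completions of $\BZ G$. An element of $\Lambda_\pm$ is a formal sum of elements of $G$ having, for each $c$, only finitely many terms $g$ with $\pm\chi(g)\leq c$. Let $\Wh_\pm(G)$ be the quotient of $K_1(\Lambda_\pm)$ by the \emph{trivial units}. These are the elements $g$ and $-g$ for $g\in G$, and the elements $1-x$ where $\pm\chi>0$ on the support of $x$. By Gaussian elimination, a matrix $1-x$ with the same support condition also has trivial class.

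If a finite based $\BZ G$-complex $F$ is acyclic over $\Lambda_\pm$, it has a torsion $\tau_\pm(F)\in\Wh_\pm(G)$. The involution of $\BZ G$ exchanges the two completions, and the $n$-dual complex satisfies
\begin{equation}\label{dual}
\tau_\pm(F^{n-*})=(-1)^{n+1}\,\overline{\tau_\mp(F)}.
\end{equation}

The matrix $b=1-e-se$ is invertible over $\BZ V_1$, with inverse $1-e-s^{-1}e$. Its class $\beta(y)\in\Wh(V_1)$ depends only on $y$, and $\beta$ is the Bass--Heller--Swan homomorphism $\rK(\BZ V)\to\Wh(V_1)$. The formula for the inverse gives
\begin{equation}\label{beta}
\overline{\beta(y)}=-\beta(\bar y).
\end{equation}
We also write $\beta(y)$ for the images of this class in $\Wh_\pm(G)$.

\begin{lem}\label{torsion}
The complex $D$ is acyclic over $\Lambda_+$ and $\Lambda_-$. There is a sign $\kappa$ such that $\tau_+(D)=\kappa\beta(y)$ and $\tau_-(D)=-\kappa\beta(y)$. The restriction of $D$ to $\widehat G$ is acyclic over both Novikov completions of $\BZ\widehat G$, and both of its torsions vanish.
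\end{lem}

\Proof For a vertex $v$, the element $v-1$ is a product of trivial units in each completion. The vertices of a simplex commute, so we may pass to the generators
\[
[\sigma]'=\prod_{v\in\sigma}(v-1)^{-1}\,[\sigma].
\]
This change of basis is compatible with $V$ and has trivial torsion. It removes the factors $v_j-1$ from \eqref{salvetti}. Since $i_0(v)s=s\,i_1(v)$, the gluing map becomes $[\sigma]'\mapsto[i_0\sigma]'-s[i_1\sigma]'$. Thus $\Lambda_\pm\otimes_{\BZ G}D$ is simply isomorphic to $\Lambda_\pm\otimes_{\BZ V_1}D'$, and it remains to examine \eqref{matrix}.

Over $\Lambda_+$, the blocks $1-s$ and $1-se$ are invertible with trivial class, and
\[
e-s=-s\,b^{-1}(1-se).
\]
Over $\Lambda_-$, the blocks $1-s$ and $e-s=-s(1-s^{-1}e)$ are invertible with trivial class, and
\[
1-se=b\,(1-s^{-1}e).
\]
The last two blocks of \eqref{matrix} lie in the same degree. This proves the first two assertions.

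The same calculation applies to $\widehat G=E\rtimes\BZ^q$, with $V$ replaced by $\BZ^q$ and $P$ by its restriction. The torsions then vanish because $\rK(\BZ[\BZ^q])=0$. \qed

\subsection{Fibering over the circle}
We use the fibering theorem of Farrell \cite{Fa} and Siebenmann \cite{Si}. For the expression of their obstruction as a Novikov torsion, see \cite{La,Pa} and \cite[Chapter 15]{Ra2}.

\begin{thm}\label{fibering}
Let $Q$ be a compact connected smooth manifold of dimension at least six, and let $\chi\colon\pi_1Q\to\BZ$ be an epimorphism with finitely presented kernel. Suppose that a fibration $\partial Q\to S^1$ representing $\chi$ is given. Suppose also that the chain complex of $\widetilde Q$ is acyclic over both Novikov completions, with both torsions zero. Then the given fibration extends to a smooth fibration $Q\to S^1$ representing $\chi$.
\end{thm}

\begin{prop}\label{thicken}
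There is a compact smooth $(d+1)$-manifold $U$ with a smooth $C$-action, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The universal cover $\widetilde U$ is contractible, and the group of lifts of the action is $G$. The set $\widetilde U^{\mathrm s}$ lies in the interior and equals $G\times_{V_1}\BR^{q+1}$. The chain complex of $(\widetilde U,\widetilde U^{\mathrm s})$ is chain homotopy equivalent to $D$.
\item The manifold $\partial U/C$ has fundamental group $G$. It fibers over $S^1$, and the fiber $\Sigma$ is a closed $(d-1)$-manifold with fundamental group $N$.
\item The induced fibration of $\partial U$ extends to $U$.
\end{enumerate}
\end{prop}

\Proof Let $C$ act on $\BC^{(d-q)/2}$ by a faithful scalar character, and put
\[
\partial_0=T^{q+1}\times S^{d-q-1}/C.
\]
This $d$-manifold has fundamental group $V_1$, and $BV_1$ is obtained from it by attaching cells of dimension at least $d-q\geq7$. Its stable tangent bundle is pulled back from the flat complex bundle $\xi$ over $BC$ defined by our representation. We regard $\xi$ as a bundle over $BG$.

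Starting from $\partial_0\times[0,1]$, attach one $k$-handle for each $k$-cell of $(BG,BV_1)$, keeping a stable identification of the tangent bundle with $\xi$. This is ordinary surgery below the middle dimension. The attaching spheres have dimension at most three, so they can be moved off the cells of $(BV_1,\partial_0)$ and embedded in the outer boundary, and the bundle data provide their framings. We obtain an oriented cobordism $Q$ from $\partial_0$ to a closed manifold $\partial_1$, such that $Q\cup_{\partial_0}BV_1\simeq BG$ and the handle chain complex of $(Q,\partial_0)$ is $D$. The dual handles have index at least $d-3$, so $\pi_1\partial_1=\pi_1Q=G$.

Let $U$ be the union of the $C$-cover of $Q$ with $T^{q+1}\times D^{d-q}$. The Borel construction of $U$ is homotopy equivalent to $Q\cup_{\partial_0}BV_1$. This gives (i).

The manifold $\partial_0$ is a product with a circle representing $s$, so it is acyclic over $\Lambda_\pm$ with trivial torsion. The chain complex of $(Q,\partial_1)$ is $D^{d+1-*}$. By the exact sequences of the two pairs, $\partial_1$ is acyclic over $\Lambda_\pm$. By \eqref{dual}, \eqref{beta} and Lemma \ref{torsion},
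\[
\tau_\pm(\partial_1)=\tau_\pm(D)-(-1)^d\,\overline{\tau_\mp(D)}=\pm\kappa\,\beta\big(y-(-1)^d\bar y\big)=0.
\]
Now Lemma \ref{fp} and Theorem \ref{fibering} give (ii), since $\partial U/C=\partial_1$.

Finally, $\pi_1U=\widehat G$, and the kernel $\widehat N$ of $\chi$ on this group is finitely presented. The pair $(U,T^{q+1}\times D^{d-q})$ has the chain complex $D$ restricted to $\widehat G$. The torus is acyclic over both Novikov completions, with trivial torsion. So (iii) follows from the last assertion of Lemma \ref{torsion} and Theorem \ref{fibering}. \qed

\subsection{The reflection trick}
We now prove Theorem \ref{realize}. Let $F$ be the fiber of $U\to S^1$. It is a compact aspherical $d$-manifold with fundamental group $\widehat N$, and its universal cover $\widetilde F$ has boundary $\widetilde\Sigma$. Note that all of $N$ acts on $\widetilde\Sigma$, although only $\widehat N$ acts on $\widetilde F$.

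Take the barycentric subdivision of a smooth triangulation of $\Sigma$, and lift it to a triangulation $T$ of $\widetilde\Sigma$. This is an infinite, locally finite flag complex. Its vertices are colored by the dimensions $0,\dots,d-1$, and $N$ acts freely and preserves the colors. Let $W$ be the right-angled Coxeter group with nerve $T$ and generators $s_v$. The coloring defines an epimorphism $W\rtimes N\to(\BZ/2)^d$ which is trivial on $N$ and injective on the finite special subgroups of $W$. Let $\Gamma$ be its kernel. Then
\[
\Gamma=W'\rtimes N,\qquad\text{where } W'=W\cap\Gamma.
\]
Define $r\colon\Gamma\to V$ to be the projection to $N$ followed by $r\colon N\to V$. Then $\pi=W'\rtimes\widehat N$.

\smallskip
\noindent\emph{Proof of (i).} Use the cells $T_v$ dual to the vertices $v$ of $T$ as mirrors on $\partial\widetilde F$. By Davis's theorem \cite[\S11.1]{Da}, the basic construction $(W\times\widetilde F)/{\sim}$ is a contractible PL manifold, on which $W\rtimes\widehat N$ acts properly and cocompactly. The stabilizers are conjugate to finite special subgroups of $W$. So $\pi$ acts freely, and the quotient is a closed aspherical $d$-manifold.

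Suppose that $xg$ centralizes $W'$, where $x\in W$ and $g\in N$. For distinct nonadjacent vertices $u,v$, the element $(s_us_v)^2$ lies in $W'$. Hence it is conjugate in $W$ to $(s_{gu}s_{gv})^2$. Applying the retraction $W\to\langle s_u,s_v\rangle$, we get $\{gu,gv\}=\{u,v\}$. Varying $v$ gives $gu=u$, so $g=1$. Now choose nonadjacent $u,v$ which are neither equal nor adjacent to a letter of $x$. The special subgroup on these vertices and the letters of $x$ is a free product, in which $x$ commutes with $(s_us_v)^2$ only if $x=1$. This proves (i).

\smallskip
\noindent\emph{Proof of (ii).} By Proposition \ref{thicken}(ii), there is an $N$-equivariant identification $\partial\widetilde U=\widetilde\Sigma\times\BR$. Form the basic construction $\CU=(W\times\widetilde U)/{\sim}$ with the mirrors $T_v\times\BR$. The chamber, the mirrors and their nonempty intersections are contractible. So $\CU$ is a finite-dimensional contractible complex \cite{Da}, and $W\rtimes N$ acts properly on it.

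The normal subgroup $\Gamma$ acts freely on the union $\CU^\partial$ of the boundaries of the chambers. Since $\chi$ is surjective on $V_1$, we have $G/V_1=N/V$. Hence $\CU^{\mathrm s}$ is a disjoint union of copies of $\BR^{q+1}$. The stabilizer in $\Gamma$ of each copy is a conjugate of $V$ in $W\rtimes N$, and the corresponding conjugate of $C$ fixes that copy pointwise.

By Smith theory, a subgroup $H\leq\Gamma$ of order $p$ has a nonempty connected fixed set in $\CU$. This set is therefore exactly one of the copies. It follows that $\CU$ is a model, and that the normalizer of $H$ is the stabilizer of that copy. Since $r$ extends to $W\rtimes N$ and $V$ is abelian, $r$ maps this stabilizer isomorphically onto $V$.

\smallskip
\noindent\emph{Proof of (iii).} We compute with the model $\CU$. The free $\Gamma$-space $\CU^\partial$ is the product of a cocompact complex with $\BR$, so it contributes zero in $\rK(\BZ V)$. There are $2^d$ orbits of chambers under $\Gamma$, with stabilizers of the form $xNx^{-1}$, $x\in W$. Since $r(xgx^{-1})=r(g)$, the complex $\BZ V\otimes_{\BZ\Gamma}C_*(\CU,\CU^{\mathrm s}\cup\CU^\partial)$ is the sum of $2^d$ copies of
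\[
\BZ V\otimes_{\BZ N}C_*(\widetilde U,\widetilde U^{\mathrm s}\cup\partial\widetilde U).
\]
By Proposition \ref{thicken}(i), $C_*(\widetilde U,\widetilde U^{\mathrm s}\cup\partial\widetilde U)$ is equivalent to the cone of a map $C_*(\widetilde\Sigma)\to D$. Here $C_*(\widetilde\Sigma)$ is a finite free $\BZ N$-complex. So Lemma \ref{class} gives $w(\Gamma,r)=\pm2^d\cdot2y$. \qed

\section{Proof of the main theorems}\label{sec-proof}

\noindent{\bf Proof of Theorem \ref{main}}\quad
Let $C$ be cyclic of order $p^2$, and choose $q\in\{1,2\}$ with $q\equiv d\bmod 2$. Regard $V_0=C\times\langle t\rangle$ as a direct factor of $V=C\times\BZ^q$. Let $y\in\rK(\BZ V_0)$ be the class of Lemma \ref{nil} for $\eta=(-1)^d$. Apply Theorem \ref{realize} to its image in $\rK(\BZ V)$, and let $r_0$ be the composite of $r$ with the projection to $V_0$. Then $w(\Gamma,r_0)=\pm2^{d+1}y$, which is not primitive because $p$ is odd. By Theorem \ref{realize}(i) and (ii), the hypotheses of Proposition \ref{primitive} on $\Gamma$ and $r_0$ hold. Hence $\Gamma$ does not act properly and cocompactly on a contractible topological manifold without boundary.

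Let $M$ be the manifold of Theorem \ref{realize}(i). As the centralizer of $\pi$ in $\Gamma$ is trivial, $\pi$ has trivial center and $C=\Gamma/\pi$ embeds in $\Out(\pi)$. Suppose that this outer action is induced by an action of $C$ on a closed manifold $M'$ homotopy equivalent to $M$. The lifts of the action to the universal cover of $M'$ form an extension of $C$ by $\pi$. An extension with centerless kernel is determined by its outer action, so this group is isomorphic to $\Gamma$. It acts properly and cocompactly on a contractible manifold, which is a contradiction. \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{second}}\quad
Let $C$ have order $23$, and let $\zeta$ be a primitive root of unity of order $23$. By Rim's theorem \cite[\S3]{Mi}, base change identifies $\rK(\BZ C)$ with the ideal class group of $\BZ[\zeta]$. This group has order three, and the maximal real subfield has class number one \cite{Wa}. So complex conjugation inverts every class. The involution $y\mapsto\bar y$ corresponds to $I\mapsto\bar I^{-1}$, and is therefore the identity. Choose $y\neq0$ and apply Theorem \ref{realize} with $V=C$.

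Put $R=\BZ[\zeta,\frac1{23}]$. The prime ideal of $\BZ[\zeta]$ above $23$ is principal, so $\rK(\BZ C)\to\rK(R)$ is injective. Hence $w(\Gamma,r)=\pm2^{d+1}y$ has nonzero image in $\rK(R)$.

The ring $R$ is flat over $\BZ C$, and $R\otimes_{\BZ C}\BZ=0$. Every nontrivial finite subgroup $H\leq\Gamma$ maps isomorphically to $C$, so
\[
R\otimes^L_{\BZ\Gamma}\BZ[\Gamma/H]=0.
\]
By Theorem \ref{realize}(ii), $\BZ[\CS]$ is a sum of modules of this form. Thus the image of $w(\Gamma,r)$ in $\rK(R)$ is the Euler characteristic of $R\otimes^L_{\BZ\Gamma}\BZ$.

Suppose that $\Gamma$ acts properly, cocompactly and cellularly on a contractible CW-complex. The stabilizers have odd order, so they preserve the orientations of the cells. The cellular chain complex is then a finite resolution of $\BZ$ by finite sums of modules $\BZ[\Gamma/H]$ with $H$ finite. After applying $R\otimes^L_{\BZ\Gamma}-$, each free orbit of cells gives a copy of $R$, and every other orbit gives zero. So the Euler characteristic of $R\otimes^L_{\BZ\Gamma}\BZ$ vanishes in $\rK(R)$, a contradiction. \qed

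\end{document}
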